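\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{clproof}{\begin{proof}\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\td}{\mathsf{td}}
\newcommand{\anc}{\mathsf{anc}}
\newcommand{\up}{\mathsf{up}}
\newcommand{\depth}{\mathsf{depth}}
\newcommand{\hgt}{\mathsf{height}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Fully dynamic elimination forests of near-optimal height\\ with update time polynomial in the treedepth}
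\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen et al.~[SODA 2021] showed how to maintain a minimum-height elimination forest of a dynamic graph of treedepth at most $d$ in time $2^{\Oh(d^2)}$ per update. We reduce the update time to amortized $d^{\Oh(1)}$, still independent of the size of the graph. In the height we lose, up to a constant, only the approximation ratio for balanced vertex separators. This gives height $\Oh(d\log d)$ deterministically and height $\Oh(d\sqrt{\log d})$ with zero-error randomization. With amortized update time $2^{\Oh(d)}$ the height is $\Oh(d)$.

The forest is stored as a vertex ranking, and the amortized number of ranks changed by an update is linear in the height bound. No promise on the graph is needed: whenever the data structure does not provide a forest, it correctly reports that the treedepth exceeds $d$.
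\end{abstract}

\section{Introduction}\label{sec:intro}

We consider a graph $G$ on a fixed set of $n$ vertices whose edges are inserted and deleted one at a time. The task is to keep a good decomposition of $G$ available at all times, at a cost per update that depends only on the width parameter in question.

The decompositions studied here are \emph{elimination forests}: rooted forests on $V(G)$ in which the ends of each edge of $G$ are comparable in the ancestor order. The least height of such a forest is the \emph{treedepth} $\td(G)$. An equivalent notion is a \emph{ranking}, an assignment of integers to vertices under which each connected subgraph has a unique vertex of largest rank. A ranking with $H$ values defines an elimination forest of height at most $H$: make the highest-ranked vertex of each component its root, remove it, and recurse.

\paragraph*{Dynamic treedepth.}
For graphs of treedepth at most $d$, Dvo\v{r}\'ak, Kupec, and T\r{u}ma~\cite{DKT} maintained a minimum-height elimination forest with update time non-elementary in $d$. Chen et al.~\cite[Theorem~1.1]{Chen} brought this down to $2^{\Oh(d^2)}$ in the worst case, matching the static algorithm of Reidl et al.~\cite{Reidl}. They also observed that an approximate forest is enough for their application to long paths. However, each of their updates processes a subgraph whose size can be exponential in $d$, so a faster static algorithm alone would not give polynomial update time. Korhonen's data structure for treewidth~\cite{Korhonen} is likewise exponential in the parameter. We prove the following.

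\begin{theorem}\label{thm:main}
Let $d\geq 2$ and let $G$ be a dynamic, initially edgeless graph on $n$ vertices. There is a data structure that after every edge insertion or deletion either holds a ranking of $G$ with at most $H$ values, or correctly reports that $\td(G)>d$. One may choose any of the following guarantees:
\begin{enumerate}[label=(\roman*),nosep]
\item $H=\Oh(d\log d)$, with deterministic amortized update time $d^{\Oh(1)}$;
\item $H=\Oh(d\sqrt{\log d})$, with expected amortized update time $d^{\Oh(1)}$, also against an adaptive adversary;
\item $H=\Oh(d)$, with deterministic amortized update time $2^{\Oh(d)}$.
\end{enumerate}
The ranks are stored explicitly, and an update changes amortized $\Oh(H)$ of them. The ancestors of a given vertex in the associated elimination forest can be listed, in order, in worst-case time $d^{\Oh(1)}$. The initialization takes time $d^{\Oh(1)}n$ and the memory usage is $d^{\Oh(1)}n+\Oh(|E(G)|)$.
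\end{theorem}

We work in the word RAM model. An edge to be deleted is specified by a pointer returned at its insertion. Under the promise $\td(G)\leq d$ of~\cite{Chen}, its endpoints suffice.

Compared with~\cite{Chen}, we give up exactness and worst-case bounds, and we use more memory by a factor $d^{\Oh(1)}$. The first loss cannot be avoided with polynomial update time unless $\mathsf{P}=\mathsf{NP}$, since even a $1.0003$-approximation of treedepth is $\mathsf{NP}$-hard~\cite{BNS}. The factor $\Oh(\sqrt{\log d})$ matches the ratio of Feige, Hajiaghayi, and Lee~\cite{FHL} for finding a single balanced separator in a static graph. For comparison, the static polynomial-time algorithms of Czerwi\'nski et al.~\cite{CNP} and of Anand~\cite{Anand} give heights $\Oh(dw\log^{3/2}w)$ and $\Oh(d\log n)$, respectively, where $w$ is the treewidth.

The height can be tied to the current treedepth. Run copies of the data structure for the parameters $2,4,\ldots,2^{\lceil\log_2 d\rceil}$; the first copy that holds a ranking has parameter at most $2\,\td(G)$.

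\paragraph*{Techniques behind Theorem~\ref{thm:main}.}
All three variants follow from one reduction of the dynamic problem to static balanced separators, which loses a constant factor in the height and a polynomial factor in the time. Its central tool is a relaxation of rankings that we call \emph{schedules}. Schedules allow us to follow, with few changes, a forest that may itself change completely after every update.

Several ingredients come from earlier work. Rebuilding a prefix of a forest, and disregarding subtrees whose pairs of neighbors are shared by many other subtrees, are ideas of~\cite{Chen}. A potential based on heights is used to rebalance tree decompositions in~\cite{KMNPS}. We use the cut-covering lemma of Kratsch and Wahlstr\"om~\cite{KW}, recently derandomized by Koana and Kumabe~\cite{KK}. Postponing insertions is due to Eppstein et al.~\cite{EGIS}. Further credits are given where the ideas appear.

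\paragraph*{Organization.}
Section~\ref{sec:overview} outlines the proof and Section~\ref{sec:prelims} collects the tools. Sections~\ref{sec:terminals} and~\ref{sec:schedules} contain the two combinatorial arguments. Sections~\ref{sec:coarse} and~\ref{sec:guide} implement the queries that these arguments need, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}.

\section{Overview}\label{sec:overview}

Let $\alpha$ be the approximation ratio for separators. The proof involves three elimination forests.

The \emph{coarse forest} has height $d^{\Oh(1)}$ and is easy to maintain. Each of its subtrees stores a small graph that preserves the cuts between the neighbors of the subtree. This reduces cut problems in $G$ with $d^{\Oh(1)}$ terminals to instances of size $d^{\Oh(1)}$. Each subtree also has a \emph{label}, which is a certified lower bound on its treedepth.

The \emph{guide} is never stored. We compute its root paths on demand, removing $\Oh(\alpha s)$ vertices to lower the largest label in the current component by $s$. Either this gives a path of length $\Oh(\alpha d)$, or it proves that some label can be raised. The latter happens amortized $d^{\Oh(1)}$ times per update.

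The \emph{output forest} follows the guide lazily. The natural potential for this purpose is the sum of ranks, but then moving a vertex from the bottom to the top is too expensive. A schedule is charged for a vertex only on those levels on which the vertex is needed as a separator. We show that whenever a schedule is higher than the guide by a large constant factor, copying a small piece of the guide makes it cheaper.

\section{Preliminaries}\label{sec:prelims}

\paragraph*{Graphs and forests.}
We identify vertex sets with the subgraphs they induce, and $N(X)$ is the set of vertices outside $X$ with a neighbor in $X$. In a rooted forest $F$, we write $F_u$ for the set of descendants of $u$ and $\anc(u)$ for the set of its ancestors; both contain $u$. We put $\anc(X)=\bigcup_{u\in X}\anc(u)$ and $\depth(u)=|\anc(u)|$, and $\hgt(u)$ is the number of vertices on a longest downward path from $u$. A \emph{prefix} is a set $P$ with $\anc(P)=P$.

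All our elimination forests are obtained by choosing a root in each component, deleting it, and recursing; this does not affect the treedepth. Thus $F_u$ is a component of the graph without the proper ancestors of $u$, and the components left after deleting a prefix are subtrees. Every connected set $C$ has a \emph{top}, that is, a vertex $x\in C$ with $C\subseteq F_x$. A linear order of the vertices defines the elimination forest in which each root chosen is the first vertex of its component. A \emph{partial elimination tree} of a connected graph is the restriction of one of its elimination trees to a prefix.

\paragraph*{Separators.}
A \emph{separation} of a graph $J$ is a partition $(A,S,B)$ of $V(J)$ with no edge between $A$ and $B$. Its \emph{order} is $|S|$, and its \emph{trace} on a set $W$ is $(A\cap W,S\cap W,B\cap W)$. Given nonnegative vertex weights $\mu$, a set $S$ is a \emph{$\beta$-separator} if each component of $J-S$ has weight at most $\beta\mu(V(J))$. The components left by a $\frac23$-separator can be grouped into two sides, each with at most $\frac23$ of the total weight.

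\begin{lemma}\label{lem:chain}
Let $T$ be an elimination forest, $C$ a set of vertices, and $Z=\{x\in C\colon \mu(T_x\cap C)>\theta\}$, where $\theta\geq\mu(C)/2$. Then $Z$ lies on one root-to-leaf path, and the top of each connected subset of $C$ of weight more than $\theta$ belongs to $Z$. In particular, for $\theta=\mu(C)/2$ the set $Z$ is a $\frac12$-separator of $C$.
\end{lemma}
\begin{proof}
Any two subtrees rooted in $Z$ intersect, and a connected set is contained in the subtree of its top.
\end{proof}

An \emph{$\alpha$-routine} receives a graph $J$, nonnegative integer weights $\mu$ that are not all zero, and an integer $s\geq1$. It returns a $\frac9{10}$-separator of size at most $\alpha s$, or correctly reports that there is no $\frac23$-separator of size at most $s$. The size of the instance is $n'=|V(J)|+\mu(V(J))$.

\begin{lemma}\label{lem:routines}
There are $\alpha$-routines with (i) $\alpha=\Oh(\log n')$, in deterministic polynomial time; (ii) $\alpha=\Oh(\sqrt{\log n'})$, in expected polynomial time; and (iii) $\alpha=1$, in deterministic time $2^{\Oh(s)}(n')^{\Oh(1)}$.
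\end{lemma}
\begin{proof}
For (i) and (ii), replace the weight of each $v$ by $3\mu(v)$ pendant leaves of weight $1$. Every $\frac23$-separator remains one, and a separator is translated back by replacing leaves with their neighbors. For weights in $\{0,1\}$ we use two known polynomial-time algorithms.

The first~\cite{LR,BGHK} finds a $\frac23$-separator of size $\Oh(\log n')$ times that of a smallest $\frac12$-separator. Before running it, we add $\mu(V(J))$ isolated vertices of weight $1$. Then $\frac23$-separators of the original instance become $\frac12$-separators, and the output gives an $\frac89$-separator of the original instance.

The second~\cite{FHL} finds a $\frac34$-separator of size $\Oh(\sqrt{\log n'})$ times that of a smallest $\frac23$-separator. It uses randomness to round a semidefinite relaxation. The guarantee of this rounding is relative to the value of the relaxation, so we repeat it until the guarantee is met, and no errors occur.

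For (iii) we use a variant of Reed's method~\cite{Reed}; see also~\cite{BF}. Scale the total weight to $1$, and keep this scale in recursive calls. Suppose that deleting a set $Z$ of at most $s$ vertices leaves components of weight at most $\frac23$. If no component of $J$ weighs more than $\frac9{10}$, we are done. Otherwise restrict $J$ to that component, fail if $s=0$, and take a rooted spanning tree. Repeatedly split off a minimal rooted subtree of weight at least $\frac1{20s}$. Counting the remainder, we get at most $20s+1$ pieces, with roots $r_1,r_2,\ldots$ and weights $w_1\geq w_2\geq\cdots$. Deleting the root of a piece breaks it into trees of weight less than $\frac1{20s}$.

Suppose first that $\sum_{r_i\in Z}w_i\leq\frac1{20}$. Take a separation $(A,Z,B)$ with $\mu(A),\mu(B)\leq\frac23$. Guess its trace on the roots, and use a maximum flow to find a minimum-order separation $(A',Z',B')$ with this trace. A vertex of $A'\setminus A$ lies in a piece whose root is in $Z$, or in one of the at most $2s$ small trees that meet $Z\cup Z'$. Hence $\mu(A')\leq\frac23+\frac3{20}<\frac9{10}$, and the same holds for $B'$.

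Otherwise, since the $w_i$ are nonincreasing, $Z$ contains more than $j/20$ of $r_1,\ldots,r_j$ for some $j$. So for some $i\geq1$ it contains $i$ of the first $20i$ roots. Guess $i$ and these roots, in at most $2^{20i}$ ways, delete them, and recurse with $s-i$. We try both cases, which gives $2^{\Oh(s)}$ branches, and verify each outcome.
\end{proof}

\paragraph*{Sketches.}
The \emph{torso} of $J$ on $Z$ is the graph on $Z$ in which two vertices are adjacent if $J$ has a path between them with no internal vertex in $Z$. For each $S\subseteq Z$, two vertices of $Z\setminus S$ are connected in $J-S$ if and only if they are connected in the torso without $S$. We use this fact freely.

Fix an integer $k\geq 1$. The torso of $J$ on a set $Z\supseteq W$ is a \emph{sketch} of $(J,W)$ if for each separation $(A,S,B)$ of $J$ of order at most $k$, there is a separation $(A',S',B')$ with the same trace on $W$ such that $S'\subseteq Z$ and $|S'|\leq|S|$. Small sketches come from the next theorem. It is \cite[Theorem~1.2]{KK}, in the undirected form given in~\cite[Lemma~3.1]{ESW}.

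\begin{theorem}[\cite{KW,KK}]\label{thm:cover}
Given a graph $J$ and $W\subseteq V(J)$, one can find in deterministic polynomial time a set $Z\supseteq W$ of size $\Oh(|W|^3)$ with the following property. For all $W_0\subseteq W$ and $A,B\subseteq W\setminus W_0$, the set $Z$ contains a minimum-size set of vertices meeting all $A$--$B$ paths in $J-W_0$.
\end{theorem}

\begin{lemma}\label{lem:sketch}
Let $W\subseteq V(J)$.
\begin{enumerate}[label=(\alph*),nosep]
\item A sketch of $(J,W)$ with $\Oh(k^3|W|^3)$ vertices can be found in time polynomial in $k$ and $|V(J)|$.
\item If $J'$ is a sketch of $(J,W)$ and $W'\subseteq W$, then each sketch of $(J',W')$ is a sketch of $(J,W')$.
\item For each component $C$ of $J-W$ such that $N(C)$ is not a clique, take a sketch of $(J[C\cup N(C)],N(C))$. The union of these sketches and $J[W]$ is a sketch of $(J,W)$.
\end{enumerate}
\end{lemma}
\begin{proof}
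(a) Replace each vertex of $W$ by $k+1$ twins and apply Theorem~\ref{thm:cover} to the set of all twins. Let $Z$ consist of $W$ and the returned vertices that are not twins. Given $(A,S,B)$ of order at most $k$, delete the twins of $S\cap W$. The returned set contains a cut of size at most $|S\setminus W|\leq k$ between the twins of $A\cap W$ and those of $B\cap W$. This cut misses a twin of each vertex of $W\setminus S$. Hence its non-twin vertices, together with $S\cap W$, form a suitable set $S'$.

(b) Move the separator into $V(J')$, restrict the separation to $J'$, move the separator again, and extend the result back to $J$. A torso of a torso is a torso.

(c) Modify a separation in each component $C$ independently, keeping its trace on $W$. If $N(C)$ is a clique, then it meets at most one of the two sides, and all of $C$ can be placed on one side.
\end{proof}

\section{Shallow trees for terminals}\label{sec:terminals}

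Let $U$ be a connected set in $G$ and let $Q\subseteq U$ be nonempty. We write $\td(U,Q)$ for the least $s$ such that in some elimination tree of $U$ all vertices of $Q$ have depth at most $s$. In this section we approximate this value in time independent of $|U|$. The graph is accessed through two queries.
\begin{itemize}[nosep]
\item $\mathtt{torso}(Z)$ returns the torso of $G[U]$ on $Z$.
\item $\mathtt{separate}(\Delta,C,\mu,s)$ receives a set $\Delta$, a component $C$ left after deleting $\Delta$ (named by one of its vertices), and integer weights on $C$. It returns a $\frac9{10}$-separator of $C$ of size at most $\alpha s$, or correctly reports that $C$ has no $\frac12$-separator of size at most $s$.
\end{itemize}

We start with the average depth. The charging argument follows the analysis of hierarchical clustering by Charikar and Chatziafratis~\cite{CC}; for elimination trees see also Szyfelbein~\cite{Szy}.

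\begin{lemma}\label{lem:average}
Given $s\geq1$ and positive integer weights $\mu$ on $Q$, one can either conclude that $\td(U,Q)>s$, or find a partial elimination tree of $U$ that contains $Q$ and satisfies $\sum_{v\in Q}\mu(v)\depth(v)\leq20\alpha s\mu(Q)$. The time and the number of queries are polynomial in $\alpha s\mu(Q)$.
\end{lemma}
\begin{proof}
Vertices outside $Q$ have weight $0$. Start with $C=U$. Find the least $s_C\in\{1,\ldots,s\}$ for which $\mathtt{separate}$ returns a separator $S_C$ of $C$. Delete the vertices of $S_C$ one by one, and recurse into the components of positive weight, which are identified using $\mathtt{torso}$. The recursion has depth at most $\mu(Q)$. Note that every $\frac12$-separator of $C$ has at least $s_C$ vertices.

Suppose that $T$ witnesses $\td(U,Q)\leq s$. By Lemma~\ref{lem:chain}, the set $Z_C=\{x\in C\colon\mu(T_x\cap C)>\mu(C)/2\}$ is a $\frac12$-separator of $C$ consisting of ancestors of one vertex of $Q$. So $s_C$ exists and $s_C\leq|Z_C|\leq s$. The sets $C$ with $x\in Z_C$ are nested, have weights less than $2\mu(T_x)$, and each weighs at most $\frac9{10}$ of the previous one. Therefore the tree we construct satisfies
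\[
\sum_{v\in Q}\mu(v)\depth(v)\leq\sum_C\mu(C)|S_C|\leq\alpha\sum_C\mu(C)|Z_C|\leq20\alpha\sum_{x\in U}\mu(T_x)\leq20\alpha s\mu(Q).
\]
If some $s_C$ does not exist or this bound fails, we conclude that $\td(U,Q)>s$.
\end{proof}

Next, we replace several trees by one that is almost as good as their average at every vertex.

\begin{lemma}\label{lem:merge}
Given elimination trees $T^1,\ldots,T^p$ of a connected graph $J$, one can find in polynomial time an elimination tree of $J$ in which each vertex $v$ has depth at most $\frac{256}p\sum_j\depth_{T^j}(v)$.
\end{lemma}
\begin{proof}
Let $j$ be a uniformly random index and put $a_v(X)=\Ex\,|\anc_{T^j}(v)\cap X|$. For a connected set $C$ we describe a nonempty sequence of deletions. Let $C_v$ be the component of $v\in C$ at its end, with $C_v=\emptyset$ if $v$ gets deleted. We ensure that at most $256\,a_v(C\setminus C_v)$ deletions take place in components containing $v$. Recursing into the remaining components then proves the lemma, as these bounds telescope.

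We maintain an integer $s$, sets $P_j\subseteq C$ of size $s$, and a current component $K$, in which the next deletions take place. The invariant is
\begin{equation}\label{eq:inv}
\Pr\big[P_j\subseteq\anc_{T^j}(v)\big]\geq\tfrac34\qquad\text{for all }v\in K.
\end{equation}
Initially $s=1$, $K=C$, and $P_j$ consists of the top of $C$ in $T^j$. Put $\nu(X)=\Ex\,|P_j\cap X|$, so that $\nu(C)=s$. The value $s$ only changes by doubling, and at most $32s$ vertices are deleted for each value. So fewer than $64s$ vertices have been deleted at any moment. If $v\in K$ and $\nu(C_v)\leq s/2$, then~\eqref{eq:inv} gives
\[
a_v(C\setminus C_v)\geq\nu(C\setminus C_v)-s/4\geq s/4.
\]
Hence the required bound holds for the deleted vertices, and every component arising from $K$ with $\nu$-weight at most $s/2$ can be declared final. At most one component is heavier. It becomes the new $K$; if there is none, we stop.

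Assume then that $\nu(K)>s/2$. By Lemma~\ref{lem:chain}, the set $\{x\in K\colon\nu(T^j_x\cap K)>s/2\}$ is a chain in $T^j$. Let $P'_j$ consist of its $2s$ highest elements, or of all of them if there are fewer. Let $K_j$ be the component of $K\setminus P'_j$ of weight more than $s/2$, or $\emptyset$ if there is none. If $K_j\neq\emptyset$, then its top belongs to the chain and lies below $P'_j$. In this case $|P'_j|=2s$ and $P'_j\subseteq\anc_{T^j}(v)$ for all $v\in K_j$.

If $\nu(K\setminus K_j)\geq s/16$ for some $j$, we delete $P'_j$ and keep $s$. This happens at most $8$ times for each value of $s$, which accounts for $16s$ deletions.

Otherwise all $K_j$ are nonempty. For $v\in K$ let $f(v)=\Pr[v\in K_j]$, and put $A_\theta=\{v\in K\colon f(v)\geq\theta\}$ and $S_\theta=N(A_\theta)\cap K$. Adjacent $u,v\in K$ satisfy $f(v)\leq f(u)+\Pr[u\in P'_j]$, so $u\in S_\theta$ implies $f(u)<\theta\leq f(u)+\Pr[u\in P'_j]$. For $\theta$ uniform in $[\frac34,1]$ we obtain
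\[
\Ex_\theta|S_\theta|\leq4\cdot2s\qquad\text{and}\qquad\Ex_\theta\,\nu(K\setminus A_\theta)\leq4\,\Ex_j\,\nu(K\setminus K_j)<s/4.
\]
By Markov's inequality, some $\theta$ satisfies both $|S_\theta|\leq16s$ and $\nu(K\setminus A_\theta)\leq s/2$. We find it by trying all the sets $A_\theta$, and delete $S_\theta$. All components outside $A_\theta$ are final. If a component of weight more than $s/2$ remains, then it lies in $A_\theta$ and so satisfies~\eqref{eq:inv} for the sets $P'_j$. We continue with this component, with $2s$, and with the sets $P'_j$.

The process ends because $s\leq|C|$. It deletes a vertex because $\nu(C)=s$, so $C$ itself is never final.
\end{proof}

The two lemmas are combined using multiplicative weights (see~\cite{AHK}).

\begin{lemma}\label{lem:terminals}
Given $s\geq1$, one can either conclude that $\td(U,Q)>s$, or find a partial elimination tree of $U$ that contains $Q$ and has height $\Oh(\alpha s)$. The time and the number of queries are polynomial in $\alpha s|Q|$. Each call to $\mathtt{separate}$ has $|\Delta|\leq2\alpha s|Q|$, total weight at most $2|Q|$, and last argument at most $s$.
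\end{lemma}
\begin{proof}
Let $q=|Q|$ and $\rho=40\alpha sq$. Start with $w(v)=1$ for $v\in Q$ and perform $q^2$ rounds. In round $j$, apply Lemma~\ref{lem:average} to $\mu(v)=\lceil q\,w(v)/w(Q)\rceil$; note that $\mu(Q)\leq2q$. Unless we learn that $\td(U,Q)>s$, we get a tree with depths $\delta_j(v)$ such that $\sum_v\mu(v)\delta_j(v)\leq\rho$. In particular $\delta_j(v)\leq\rho$. Multiply each $w(v)$ by $1+\delta_j(v)/\rho\geq2^{\delta_j(v)/\rho}$. This multiplies $w(Q)$ by at most $1+1/q$, so at the end $w(Q)\leq qe^q\leq2^{3q}$. Hence $q^{-2}\sum_j\delta_j(v)\leq3\rho/q=120\alpha s$ for every $v\in Q$.

Let $J$ be the torso of $G[U]$ on the union of these partial trees. Each of them extends to an elimination tree of $J$, and each elimination tree of $J$ is a partial elimination tree of $U$. Apply Lemma~\ref{lem:merge} in $J$ and restrict the result to $\anc(Q)$.
\end{proof}

\section{Schedules}\label{sec:schedules}

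\begin{definition}
A \emph{schedule} of length $H$ for $G$ is a sequence of vertex sets $X_0=V(G),X_1,\ldots,X_H$ such that for each $t\geq1$, every connected set disjoint from $X_t$ contains at most one vertex of $X_{t-1}$. An \emph{entry} is a pair $(v,t)$ with $t\geq1$ and $v\in X_t$. The \emph{cost} of a schedule is its number of entries.
\end{definition}

The sets need not be nested. Still, if $X_H=\emptyset$, then $v\mapsto\max\{t\colon v\in X_t\}$ is a ranking with at most $H$ values. Indeed, a connected set whose largest rank is $t$ avoids $X_{t+1}$, so it has only one vertex in $X_t$.

Let $h\geq 1$ be an integer, and let $T$ be an elimination forest of $G$. We use two queries.
\begin{itemize}[nosep]
\item $\mathtt{path}(v)$ either returns the ancestors of $v$ in $T$, in order, or \emph{aborts}. It never returns more than $h$ vertices.
\item $\mathtt{list}(\Delta,C,X_t,i)$ returns $\min(i,|C\cap X_t|)$ vertices of $C\cap X_t$, where $C$ is a component of $G-\Delta$. We charge it one step, plus one for each vertex returned.
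\end{itemize}

\begin{lemma}\label{lem:improve}
Let $\kappa=200$ and $H=\kappa h+1$. There is an algorithm that receives a schedule of length $H$ and a vertex of $X_H$, and first performs $h^{\Oh(1)}$ steps and queries without changing the schedule. Unless a query aborts, it then produces a schedule whose cost is smaller by some $g\geq1$. This second stage changes at most $8g$ entries, takes $g\cdot h^{\Oh(1)}$ steps, and does not use $\mathtt{path}$. All calls to $\mathtt{list}$ have $|\Delta|\leq h$.
\end{lemma}
\begin{proof}
All tree notions refer to $T$. Let $r$ be the root above the given vertex. For a set $\Aa$ of vertices, let $\up(\Aa)$ be the set of their proper ancestors. Put $y_t(x)=|X_t\cap T_x|$ and $y_t(\Aa)=\sum_{x\in\Aa}y_t(x)$. The $i$th \emph{window} consists of the $\kappa$ levels $t$ with $H-\kappa i<t\leq H-\kappa(i-1)$, and is devoted to the vertices of depth $i$. Let $\tau(x)=H-\kappa\cdot\depth(x)$ be the first level below the window of $x$. Finally, let $M=11hH$.

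\paragraph*{The sweep.}
We maintain a region $R$, initially $T_r$. For $t=H,H-1,\ldots,1$ we compute a set $\Aa_t$ of \emph{open} vertices in three steps.
\begin{enumerate}[nosep]
\item For $t=H$, the only \emph{candidate} is $r$. For $t<H$, the candidates are the vertices of $\Aa_{t+1}$ if $t$ and $t+1$ are in the same window, and all their children otherwise. A candidate $x$ is \emph{nonempty} if $y_t(x)\geq1$.
\item Call a vertex $z$ \emph{crowded} if the subtrees of the candidates strictly below $z$ contain at least $M$ vertices of $X_t$. If there is a crowded vertex, take a deepest one $z$, and choose $M$ such vertices of $X_t$. \emph{Shrink} $R$ to the union of the subtrees $T_c$, over children $c$ of $z$, that contain a chosen vertex. Discard the candidates outside $R$.
\item Among all sets $\Aa$ of remaining nonempty candidates, let $\Aa_t$ maximize $y_t(\Aa)-4|\up(\Aa)|$. Every other remaining candidate $x$ is \emph{closed}; we put $t_x=t$ and $y_x=y_t(x)$.
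\end{enumerate}
Each new region is contained in the previous one. Indeed, all candidates lie in $R$, and if an ancestor of the previous $z$ is crowded, then so is that $z$.

After step~2 there are at most $M^2$ nonempty candidates: there are at most $M$ children $c$, none of them is crowded, and if no shrinking occurs then $r$ is not crowded. To perform step~2 and find these candidates, it suffices to list up to $M+1$ vertices of $X_t\cap T_x$ for each $x\in\Aa_{t+1}$, and to call $\mathtt{path}$ on them. In step~3, a candidate with $y_t(x)>4h$ belongs to every maximizer, so we only count up to $4h+1$. The maximizer is found by dynamic programming on the tree formed by the ancestors of the nonempty candidates. Thus the sweep takes $h^{\Oh(1)}$ steps and queries. Assume that none of them aborts. Then all nonempty candidates considered in step~3 have depth at most $h$, and so $\Aa_1=\emptyset$.

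\paragraph*{The new schedule.}
From now on $R$ is the final region. Let $P$ be the set of vertices of $R$ that are open throughout their window, and let $\Ll$ be the set of closed vertices in $R$. The topmost vertices of $R$ were all candidates, and no vertex of $R$ was discarded. So $R$ is partitioned into $P$ and the subtrees $T_x$ for $x\in\Ll$. For $p\in P$, let $e(p)$ be the highest level $t\leq\tau(p)$ with $p\notin\up(\Aa_t)$, and let
\[
b(p)=\tau(p)+\max\big(\{0\}\cup\{\,y_x+1-(\depth(x)-\depth(p))\colon x\in\Ll\cap T_p\,\}\big).
\]
We define sets $X'_t$ as follows, ignoring levels above $H$.
\begin{itemize}[nosep]
\item For $x\in\Ll$, write $X_{t_x}\cap T_x=\{v_0,\ldots,v_{y_x-1}\}$. For $t\geq t_x$ put $X'_t\cap T_x=\{v_i\colon t\leq t_x+i\}$. On levels $t\leq t_x$ nothing changes in $T_x$.
\item A vertex $p\in P$ is absent from $X'_t$ for $t>b(p)$, present for $e(p)\leq t\leq b(p)$, and unchanged for $t<e(p)$.
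\item The vertices of $N(R)$ are added to all levels. Nothing else changes outside $R$.
\end{itemize}

\begin{claim}
The sets $X'_t$ form a schedule.
\end{claim}
\begin{clproof}
If $p'\in P$ and $x\in\Ll$ are proper descendants of $p\in P$, then
\begin{equation}\label{eq:nest}
e(p)\leq e(p'),\qquad e(p)\leq t_x,\qquad b(p')<b(p),\qquad t_x+y_x\leq b(p).
\end{equation}
The first two inequalities hold because $p$ has an open proper descendant on each level $t\leq\tau(p)$ with $t>e(p')$ or $t>t_x$. It suffices to check the last two for children of $p$. There, $b(p)\geq b(p')+\kappa-1$, and $b(p)\geq\tau(p)+y_x\geq t_x+y_x$.

Let $C$ be a connected set disjoint from $X'_t$, where $t\geq1$. As $C$ avoids $N(R)$, either nothing has changed on $C$, or $C\subseteq R$. Suppose that the top of $C$ lies in $T_x$ for some $x\in\Ll$. If $t\leq t_x$, then levels $t$ and $t-1$ are unchanged on $C$. If $t>t_x$, then $X'_{t-1}\setminus X'_t$ has at most one vertex in $T_x$.

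It remains to consider a top $p\in P$. Since $p\notin X'_t$, we have $t<e(p)$ or $t>b(p)$. By~\eqref{eq:nest}, in the first case levels $t$ and $t-1$ are unchanged on $T_p$, and in the second case $X'_{t-1}\cap T_p\subseteq\{p\}$.
\end{clproof}

\paragraph*{The cost.}
Let $I$ be the number of old entries $(v,t)$ such that $v\in R$ and $v$ has an ancestor in $\Aa_t$. These are exactly the entries with $v\in T_x$ and $t>t_x$ for some $x\in\Ll$, and those with $v\in P$ and $t>\tau(v)$. The region $R$ is closed under descendants, so comparing $\Aa_t$ with $\Aa_t\setminus R$ in step~3 gives $4|\up(\Aa_t)\cap R|\leq y_t(\Aa_t\cap R)$. Also, open vertices are nonempty. Hence
\begin{equation}\label{eq:rent}
\sum_t|\up(\Aa_t)\cap R|\leq I/4\qquad\text{and}\qquad\kappa|P|\leq\sum_t|\Aa_t\cap R|\leq I.
\end{equation}

The new schedule is obtained by erasing the $I$ entries and then adding some number $I'$ of entries. Each $T_x$ receives at most $\binom{y_x}2$ of them. The vertices $p\in P$ receive at most $\sum_p(b(p)-\tau(p))\leq\sum_x\binom{y_x+1}2$ entries above the levels $\tau(p)$. By~\eqref{eq:rent}, they receive at most $\sum_p(\tau(p)-e(p)+1)\leq I/4+I/\kappa$ other entries. Writing $\Sigma=\sum_{x\in\Ll}y_x^2$, we get
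\begin{equation}\label{eq:added}
I'\leq\Sigma+I/4+I/200+H|N(R)|.
\end{equation}

\begin{claim}\label{cl:squares}
We have $\Sigma\leq I/5+16h^2$. If $R$ was never shrunk, then $\Sigma\leq I/5$.
\end{claim}
\begin{clproof}
Fix a level $t$. Let $x_1,\ldots,x_q$ be the nonempty vertices of $\Ll$ closed on this level, ordered so that the numbers $y_{x_i}$ are nonincreasing. Define
\[
\Pi_i=\up(\{x_i\})\setminus\up(\Aa_t\cup\{x_1,\ldots,x_{i-1}\}).
\]
This is a path formed by the $|\Pi_i|$ nearest proper ancestors of $x_i$. Comparing $\Aa_t$ with $\Aa_t\cup\{x_1,\ldots,x_i\}$ gives $\sum_{j\leq i}y_{x_j}\leq4\sum_{j\leq i}|\Pi_j|$ for each $i$. Summation by parts yields $\sum_iy_{x_i}^2\leq4\sum_iy_{x_i}|\Pi_i|$. By the Cauchy--Schwarz inequality, $\sum_iy_{x_i}^2\leq16\sum_i|\Pi_i|^2$.

A vertex of $\Pi_i$ has no descendant in $\Aa_t$, so no later candidate lies below it. Hence the paths $\Pi$ obtained over all levels are pairwise disjoint. The $a$th vertex of such a path, counted from below, belongs to $\Aa_{t'}\cup\up(\Aa_{t'})$ for all levels $t'$ of $a$ full windows. By~\eqref{eq:rent}, the paths contained in $R$ therefore satisfy $\sum\kappa|\Pi|^2/2\leq5I/4$. Their contribution to the bound on $\Sigma$ is at most $40I/\kappa=I/5$. Any other path contains the vertex $z$ of the last shrinking. So there is at most one such path, and it has at most $h$ vertices.
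\end{clproof}

If $R$ was never shrunk, then $N(R)=\emptyset$, and so $I'\leq I/2$. Moreover $I\geq1$, because $\Aa_H=\{r\}$.

Otherwise $|N(R)|\leq h$. As $16h^2\leq hH$, inequality~\eqref{eq:added} and Claim~\ref{cl:squares} give $I'\leq I/2+2hH$. Each of the $M$ vertices chosen in the last shrinking lies below a candidate in $R$ that is open or closed on that level. Hence $11hH=M\leq I+\Sigma\leq6I/5+hH$. This implies $I\geq8hH$ and $I'\leq3I/4$.

In both cases the cost drops by $g=I-I'\geq I/4>0$, and at most $2I\leq8g$ entries change. The entries to be erased are found by listing $X_t\cap T_x\cap R$ for each $t$ and $x\in\Aa_t$; here $T_x\cap R$ is a union of at most $M$ subtrees with known roots. The entries to be added in $R$ are known from the sweep. Finally, $N(R)\subseteq\anc(z)$, and we may add all of $\anc(z)$ to all levels instead. Adding a vertex to all levels keeps a schedule valid, and we only used the bound $h$ on the size of this set.
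\end{proof}

\section{Coarse data structure}\label{sec:coarse}

Let $L=2000\alpha d^2$ and $D=dL$, where $\alpha$ is a positive integer. We maintain an elimination forest $F$ of $G$ of height at most $D+1$. Each vertex carries a subset of a set $\Gamma$ of \emph{colors}. The values of $\alpha$, $|\Gamma|$, and the sketch parameter $k$ are fixed in Section~\ref{sec:main}, and all of them are $d^{\Oh(1)}$. An operation is \emph{fast} if its worst-case time is polynomial in $d$ and in the size of its arguments.

Let $G^+$ be obtained from $G$ by adding each color as a vertex, adjacent to the vertices that carry it. Put $\partial(u)=N_{G^+}(F_u)$. Thus $\partial(u)$ consists of $N(F_u)$ and the colors present in $F_u$.

\begin{lemma}\label{lem:coarse}
One can store $G$, $F$, and the colors in space $d^{\Oh(1)}n$ so that the following operations are fast.
\begin{enumerate}[label=(\alph*),nosep]
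\item Return $\anc(u)$ or $\partial(u)$, or a vertex of a given color, or the torso of $G$ on a given set.
\item Change the colors of a vertex.
\item \emph{Rebuild} a prefix $P$, given with a linear order: optionally insert or delete an edge inside $P$, and replace $F$ by the forest of the order that starts with $P$ and continues by old depth. The new height must be at most $D+1$.
\item Answer $\mathtt{list}(\Delta,C,c,i)$ for a color $c$; here the time bound is per vertex returned.
\item Given $u$, a color $c$, and $W\subseteq F_u$ with $|W|+D+|\Gamma|\leq k$, return a minimum-size set meeting all paths in $F_u$ from $W$ to vertices of color $c$.
\item Answer $\mathtt{separate}(\Delta,C,\mu,s)$ for a component $C$ of $G-\Delta$, provided that $|\Delta|+s+|\Gamma|\leq k$. This uses one call to the $\alpha$-routine, whose time is not counted.
\end{enumerate}
\end{lemma}
\begin{proof}
We store the sets $\partial(u)$ and a list of the vertices of each color. For distinct $x,y\in V(G^+)$ we store the doubly linked list $\Lambda(x,y)=\{u\colon x,y\in\partial(u)\}$ and its length, provided it is nonempty. Each $u$ has pointers to its occurrences. If $xy$ is an edge or $\Lambda(x,y)\neq\emptyset$, then $x$ and $y$ are comparable, where we regard the colors as a chain above all roots. We file the edge or the list at the deeper of the two, in a table of size at most $D+|\Gamma|$.

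Call a pair $xy$ \emph{heavy} if $|\Lambda(x,y)|>k(D+1)$, and \emph{light} otherwise. Let $G^*$ be $G^+$ with all heavy pairs added as edges. A heavy list has $k+1$ members of equal depth, whose subtrees provide $k+1$ internally disjoint $x$--$y$ paths. So $G^*$ and $G^+$ have the same separations of order at most $k$. Moreover $N_{G^*}(F_v)=\partial(v)$ for all $v$: if $x\in F_v$ and $u\in\Lambda(x,y)$, then $F_u\subseteq F_v$, so $y$ has a neighbor in $F_v$ already in $G^+$. For each $u$, let $G_u=G^*[F_u\cup\partial(u)]$. We store a sketch of $(G_u,\partial(u))$ with $\Oh(k^3|\partial(u)|^3)$ vertices.

This sketch can be computed fast from the sketches of the children. Put $W=\partial(u)\cup\{u\}$. The components of $G_u-W$ are the subtrees of the children of $u$. A child $w$ for which $\partial(w)$ is not a clique in $G^*$ occurs on the list of a light pair in $W$. We find all such children by scanning these lists, and apply parts (c), (a), and (b) of Lemma~\ref{lem:sketch}. In the same way, a sketch of $(G^*,P\cup\Gamma)$ can be computed fast for every prefix $P$.

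(a) If $N(F_u)=\emptyset$, then $u$ is a root. Otherwise its parent is the unique $p\in N(F_u)$ with $N(F_u)\setminus\{p\}\subseteq\partial(p)$. For a prefix $P$, two vertices $x,y$ are adjacent in the torso of $G^+$ on $P\cup\Gamma$ if and only if $xy\in E(G^+)$ or $\Lambda(x,y)\not\subseteq P$. The latter is tested by reading at most $|P|+1$ list elements. Deleting $\Gamma$ gives the torso of $G$ on $P$, from which we get the torso on any subset of $P$.

(b), (c) Recoloring $v$ is treated as rebuilding $\anc(v)$ in the old order. For $u\notin P$, neither $F_u$ nor $\partial(u)$ changes. For $u\in P$, the new parent and the new $\partial(u)$ are determined by the torso on $P\cup\Gamma$. We update the lists and refile the pairs inside $P$. The graph $G_u$ for $u\notin P$ changes only if $u\in\Lambda(x,y)$ for some $x,y\in P\cup\Gamma$ whose adjacency in $G^*$ has changed. Such a pair is light before or after the operation, so its list has at most $k(D+1)+|P|$ elements. We recompute the sketches of these vertices and of the vertices of $P$ from the bottom up.

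(d) Let $v$ be the vertex naming $C$, and let $P=\anc(\Delta\cup\{v\})$. The torso gives $C\cap P$, and the rest of $C$ consists of the components of $G-P$ adjacent to $C\cap P$. If no vertex of $C\cap P$ has color $c$, we look for $p\in C\cap P$ and $u\in\Lambda(p,c)\setminus P$. These exist exactly when $c$ occurs in $C\setminus P$. As long as $u$ does not have color $c$, we replace it by a member of $\Lambda(u,c)$, which is a proper descendant. To list further vertices, we remove the color from the vertex found and repeat. The colors are restored at the end.

(e) Consider the separations $(A,S,B)$ of $G^+$ with $N(F_u)\cup(\Gamma\setminus\{c\})\subseteq S$, $W\cap B=\emptyset$, and $c\in B$. For one of minimum order, $S\cap F_u$ is the required set. This order is at most $k$, as we may put $W$ into $S$. So it suffices to compute a maximum flow in a sketch of $(G^*,\anc(W\cup\{u\})\cup\Gamma)$.

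(f) Let $P$ consist of the ancestors of $\Delta$ and of the support of $\mu$. Take a sketch of $(G^*,P\cup\Gamma)$, delete $\Delta\cup\Gamma$, and run the routine on the resulting graph $J$. If it returns $S$, then $S\cap C$ is a $\frac9{10}$-separator of $C$. Conversely, let $Z$ be a $\frac12$-separator of $C$ with $|Z|\leq s$. Then $G^+$ has a separation with separator $Z\cup\Delta\cup\Gamma$ and at most $\frac23$ of the weight on each side. Its order is at most $k$, so by the definition of a sketch $J$ has a $\frac23$-separator of size at most $s$. Hence a negative report is correct.
\end{proof}

\paragraph*{Labels.}
Each vertex has a \emph{label} $\ell(u)\in\{1,\ldots,d+1\}$, initially $1$. We maintain that $\ell(u)\leq\td(F_u)$ and that no label exceeds the label of the parent. Let $Y_\lambda$ be the set of vertices that have label at least $\lambda$, but have no proper descendant with this property. The subtrees rooted in $Y_\lambda$ are pairwise disjoint, and $\ell(u)\geq\lambda$ if and only if $F_u$ meets $Y_\lambda$. We use one color for each set $Y_\lambda$ and one for each value of $\hgt(\cdot)$.

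When we learn that $\td(F_u)>\ell(u)$, we \emph{raise} $u$: we increase $\ell(u)$ by one, and increase the labels of its ancestors where necessary. For instance, $u$ can be raised if $F_u$ contains two disjoint subtrees whose roots have label $\ell(u)$, because the root of an optimum elimination tree of $F_u$ misses one of them. A raise changes only the colors of $\anc(u)$.

After rebuilding $P$, we remove the height and label colors from $P$ and process $P$ from the bottom up. Each $u\in P$ receives its new height and, as its label, the largest label of a proper descendant, or $1$ if there is none. Both are read from $\partial(u)$. Thus raises and rebuilds are fast.

\paragraph*{Rebalancing.}
We use the following observation. Suppose that a new subtree contains no new edge, and that on this subtree the new order puts old ancestors before their descendants. Then its root is its old top, and by induction each chain in it was a chain before.

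\begin{lemma}\label{lem:rebalance}
Suppose that all labels are at most $d$ and $F$ has height $D+1$. In time $d^{\Oh(1)}$ and with at most one call to the routine, one can either raise a vertex, or rebuild a prefix of size at most $\alpha d(D+1)$ so that $\sum_v\hgt(v)$ decreases and the height of $F$ does not increase.
\end{lemma}
\begin{proof}
We walk down from a vertex $v$ of height $D+1$, maintaining $\hgt(v)>L\cdot\ell(v)$. Put $j=\hgt(v)-L\geq1$, and list up to two vertices of height $j$ in $F_v$. Suppose that there are two. If both have label $\ell(v)$, we raise $v$. Otherwise we move to one with a smaller label, which can happen fewer than $d$ times.

So assume that there is only one. The vertices of $F_v$ of height more than $j$ are its ancestors, so they form a path $W$ with $L$ vertices. Call $\mathtt{separate}$ on $F_v$ with $s=d$ and unit weights on $W$. If the answer is negative, then $\td(F_v)>d$ by Lemma~\ref{lem:chain}, and we raise $v$. Otherwise we obtain $S$ with $|S|\leq\alpha d\leq L/40$. We rebuild $\anc(S)$ in the following order: the proper ancestors of $v$ by depth, then $S$, and then the rest by depth.

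For $x\in F_v\setminus S$, each new chain below $x$ is an old chain within one component of $F_v\setminus S$. So the new height of $x$ is at most its old height, and at most $j+\frac9{10}L$. The new tree on $F_v$ has height at most $j+\frac9{10}L+|S|\leq j+L$, hence no height outside $S$ increases. Among the $L/20$ highest vertices of $W$, at least $L/40$ are outside $S$, and each of those loses at least $L/20$. The total loss is at least $L^2/800>\alpha dD$, while the vertices of $S$ gain at most $\alpha dD$.
\end{proof}

\section{The guide}\label{sec:guide}

We now implement the query $\mathtt{path}$ of Section~\ref{sec:schedules}.

\begin{lemma}\label{lem:guide}
There is an absolute integer constant $c$ such that the following holds for $h=c\alpha d$ and $k\geq|\Gamma|+20\alpha dh(D+1)$. Suppose that all labels are at most $d$. Then a sequence of $d^{\Oh(1)}$ queries $\mathtt{path}$ can be answered, up to the first abort, consistently with one elimination forest $T$ of $G$. This takes $d^{\Oh(1)}$ time and calls to the routine, each with $s\leq6d$. If a query aborts, then a vertex is raised.
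\end{lemma}
\begin{proof}
To answer $\mathtt{path}(v)$, we delete vertices one at a time until $v$ is deleted, and return the deleted vertices in order. Let $\Delta$ be the set deleted so far and let $C$ be the component of $v$ in $G-\Delta$. The next vertex is always taken from $C$. These deletions are only simulated.

The process is divided into \emph{epochs}. At the start of an epoch, let $u$ be the top of $C$ in $F$, found using the height colors, and let $\lambda=\ell(u)$. If $F_u$ contains two vertices of $Y_\lambda$, we raise $u$ and abort. Otherwise it contains exactly one, which we delete if it lies in $C$. Then we run \emph{phases} $s=1,2,4,\ldots$, maintaining at the start of each that
\[
s\leq\lambda\qquad\text{and}\qquad C\cap Y_{\lambda-s+1}=\emptyset.
\]

In phase $s$, let $W=\{x\in C\colon\ell(x)>\lambda-s\}$. For $x\in W$ the connected set $F_x$ meets $Y_{\lambda-s+1}$, so it leaves $C$ and hence meets $\Delta$. Thus $W\subseteq\anc(\Delta)$, and $W$ can be computed from a torso. If $2s>\lambda$, put $Q=W$. Otherwise let $Q$ be a minimum-size set meeting all paths in $F_u$ from $W$ to $Y=Y_{\lambda-2s+1}$.

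\begin{claim}\label{cl:linked}
If $Q\neq\emptyset$ and $\td(F_u)\leq\lambda$, then $\td(F_u,Q)\leq6s$.
\end{claim}
\begin{clproof}
This is clear if $2s>\lambda$. Otherwise take an elimination tree of $F_u$ of height at most $\lambda$, and let $B$ be one of its subtrees rooted at depth $2s+1$. Then $\td(B)\leq\lambda-2s$, and the set $B'=N(B)\cap F_u$ has at most $2s$ vertices. For $y\in Y\cap B$, the connected set $F_y\subseteq F_u$ has treedepth more than $\lambda-2s$, so it meets $B'$. These sets are disjoint, hence $|Y\cap B|\leq2s$.

By Menger's theorem, $F_u$ contains $|Q|$ disjoint paths from $Q$ to $Y$. Each of them that starts in $B$ ends in $Y\cap B$ or meets $B'$. So $|Q\cap B|\leq4s$. Now keep the first $2s$ levels of the tree, and in each $B$ delete the vertices of $Q$ first.
\end{clproof}

If $Q\neq\emptyset$, we apply Lemma~\ref{lem:terminals} to $U=F_u$, $Q$, and $6s$. Its queries are answered by Lemma~\ref{lem:coarse}, with $N(F_u)$ added to the deleted set. (For $\mathtt{torso}(Z)$, take the torso of $G$ on $Z\cup N(F_u)$ and delete $N(F_u)$.) If we learn that $\td(F_u,Q)>6s$, then Claim~\ref{cl:linked} allows us to raise $u$, and we abort. Otherwise we obtain a partial elimination tree of $F_u$ of height $\Oh(\alpha s)$ that contains $Q$. As long as $C$ meets $Q$, we delete the top of $C$ in this tree. The vertices deleted in this way form a chain, so there are $\Oh(\alpha s)$ of them.

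Now $C$ avoids $Q$. If it also avoids $W$, the epoch ends. Otherwise $2s\leq\lambda$, and $C$ is a connected subset of $F_u\setminus Q$ that meets $W$. So it avoids $Y$, and phase $2s$ can begin.

An epoch whose last phase is $s$ deletes $\Oh(\alpha s)$ vertices, and the next epoch starts with a label at most $\lambda-s$. Since also $s\leq\lambda$ in the last epoch, these values $s$ sum to at most $d$. Hence $|\Delta|\leq h$ at all times, for a suitable absolute constant $c$. Consequently $|Q|\leq|W|\leq h(D+1)$, and each call to $\mathtt{separate}$ deletes at most $D+12\alpha dh(D+1)$ vertices. So the conditions on $k$ in Lemma~\ref{lem:coarse} hold, and the time is as claimed.

Finally, we record the set $Q$ and the partial tree computed for each triple $(u,s,W)$, and reuse them throughout the sequence of queries. Then the processes for two vertices make the same choices as long as these vertices are in the same component. Hence the answers form a prefix of an elimination forest $T$ of $G$.
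\end{proof}

\section{Amortization and the main result}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h=c\alpha d$ and $H=200h+1$. The set $\Gamma$ consists of the height colors, the label colors, and one color for each set $X_1,\ldots,X_H$ of a schedule. Let $k=|\Gamma|+20\alpha dh(D+1)$. All instances given to the routine have $s\leq6d$ and size $(\alpha d)^{\Oh(1)}$, with an exponent that does not depend on $\alpha$. By Lemma~\ref{lem:routines}, we can therefore take $\alpha=\Oh(\log d)$, $\alpha=\Oh(\sqrt{\log d})$, or $\alpha=1$. One call then costs $d^{\Oh(1)}$, expected $d^{\Oh(1)}$, or $2^{\Oh(d)}$ time, respectively.

\paragraph*{Updates.}
The coarse data structure and the schedule are kept for a spanning subgraph $G'$ of $G$. As in~\cite{EGIS,Chen}, the other edges wait in a doubly linked queue. Initially $X_1=\cdots=X_H=\emptyset$. An inserted edge is appended to the queue. A deleted edge $ab$ is removed from the queue if it is there. Otherwise we remove it from $G'$ by rebuilding $\anc(\{a,b\})$ in the order of depth. This does not increase the height of $F$, and the schedule stays valid. After each update we repeatedly apply the first applicable rule below.
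\begin{enumerate}[nosep]
\item If some label equals $d+1$, report that $\td(G)>d$ and stop.
\item If $F$ has height $D+1$, apply Lemma~\ref{lem:rebalance}.
\item If $X_H\neq\emptyset$, apply Lemma~\ref{lem:improve}, answering its queries by Lemmas~\ref{lem:coarse} and~\ref{lem:guide}.
\item If the queue is nonempty, move an edge $ab$ from it to $G'$. To do so, rebuild $\anc(\{a,b\})$ with $a$ first and the other vertices by depth, and add $a$ to all the sets $X_t$.
\item Otherwise stop.
\end{enumerate}
Rule~1 is correct since labels are lower bounds on the treedepth of subgraphs of $G$. Rule~4 is applied when $F$ has height at most $D$. Every new chain is an old chain, apart from $a$, so the new height is at most $D+1$. The schedule stays valid because a set disjoint from some $X_t$ does not contain $a$. When Rule~5 is reached, we have $G'=G$ and $X_H=\emptyset$, so the numbers $\max\{t\colon v\in X_t\}$ form the required ranking. We store them and update them together with the entries. If $\td(G)\leq d$ always holds, then the queue is empty between updates, so no pointers to edges are needed.

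To list the ancestors of $v$ in the output forest, let $C$ be the component of $v$. Use $\mathtt{list}$ to find the largest $t$ such that $X_t$ meets $C$; if $t=0$, then $C=\{v\}$. The unique vertex of $X_t\cap C$ is the next ancestor. Add it to $\Delta$ and repeat, at most $H$ times in total. This takes worst-case time $d^{\Oh(1)}$ and does not call the routine.

\paragraph*{Running time.}
Consider the first $m$ updates. They cause at most $m$ edge changes in $G'$. We track three quantities.

The sum $\sum_v(\hgt(v)-1)$ is nonnegative and starts at $0$. An edge change increases it by at most $2(D+1)^2$, and each rebuild in Rule~2 decreases it. So there are $m\cdot d^{\Oh(1)}$ rebuilds in total, each of a prefix of size $d^{\Oh(1)}$.

The sum $\sum_v(\ell(v)-1)$ starts at $0$ and never exceeds $2md$, since isolated vertices have label $1$. Each raise increases it, and rebuilding $P$ decreases it by at most $d|P|$. So there are $m\cdot d^{\Oh(1)}$ raises. This bounds the number of the remaining applications of Rule~2, and of the aborted applications of Rule~3.

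The cost of the schedule starts at $0$ and increases only in Rule~4, by at most $H$ each time. So the gains $g$ in the successful applications of Rule~3 sum to at most $mH$. These applications take time $m\cdot d^{\Oh(1)}$ and change at most $8mH$ entries.

Altogether we spend $m\cdot d^{\Oh(1)}$ time and calls to the routine, and make at most $9mH$ changes of ranks. These bounds hold for all valid answers of the routine and for all update sequences. Hence the expected time in variant~(ii) is as claimed also when the updates are chosen adaptively. The bounds on initialization and memory follow from the representation in Lemma~\ref{lem:coarse}, with the queue added.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

We have shown that an elimination forest can be maintained within a constant times the approximation ratio for static balanced separators, with an amortized overhead polynomial in $d$. A better routine in Lemma~\ref{lem:routines} would improve Theorem~\ref{thm:main} directly.

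Two questions remain. First, can the bounds be made worst-case, as in~\cite{Chen}? Our analysis is amortized in the coarse forest, in the labels, and in the schedule. Second, our constants are large and we have not tried to optimize them. Can height $(1+\varepsilon)d$ be maintained in time $2^{\Oh(d)}$ per update, for every fixed $\varepsilon>0$?

\end{document}
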